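# Difference between the localization transitions of highly connected graphs and of the Bethe lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Anderson model on graphs with $N$ sites and connectivity $K=N^{\alpha}$, $0<\alpha<1$. We prove that on every such graph localization and Poisson statistics set in at a disorder smaller, by a constant factor, than the Bethe lattice value $4K\ln K$. For $\alpha>1/2$ we locate the transition on random regular graphs, and on all deterministic graphs satisfying a simple pseudo-randomness condition. It takes place at $W_c\simeq(4/\pi)K\ln(N/K)$. Below $W_c$ the eigenstates are delocalized but non-ergodic: they occupy $(N/K)e^{-\pi W/4K}N^{o(1)}$ sites. To this accuracy, no graph of the same size and connectivity has more extended eigenstates. The hopping is not random, and the proofs take all loops into account.

---

The Bethe lattice is the usual reference for localization in high dimensions and in Fock space. Biroli, Ribeiro-Teixeira and Tarzia [1] questioned whether its transition, at $W_L$, tells the whole story for a large finite graph. For random regular graphs of degree three they reported Poisson statistics in a window $W_T<W<W_L$, together with delocalized states that occupy a vanishing fraction of the sites. Their evidence was numerical, supported by a mapping to directed polymers.

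At fixed connectivity these observations have since been attributed to a finite-size crossover [2]. The rigorous results point the same way. Quantum ergodicity [3] and, in a recent preprint, GOE statistics [4] have been obtained at weak disorder. For large fixed degree and Gaussian disorder, energy-averaged eigenvector observables have the same mobility edge as the tree [5]. A non-ergodic delocalized phase has been established for the Rosenzweig–Porter ensemble [6], where the hopping is a full random matrix.

Here we show that both effects, Poisson statistics below $W_L$ and non-ergodic delocalization, survive the limit $N\to\infty$ in the ordinary Anderson model when the connectivity is a power of the size. They occur on opposite sides of a transition that we compute.

We consider a graph with $N$ sites and degrees at most $d=K+1$, unit hopping, and independent site energies uniform in $[-W/2,W/2]$. After division by $W$ the Hamiltonian is
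$$H=V+T,\qquad T_{ij}=-t\ \text{ for } i\sim j,\qquad t=1/W,$$
with $V_i$ uniform in $[-\frac12,\frac12]$. We let $N\to\infty$ with
$$K=N^{\alpha+o(1)},\qquad W=(w+o(1))\,K\ln K,$$
where $0<\alpha<1$ and $w>0$ are fixed. In these units the Bethe lattice transition is at $w=4$ [7]. Bapst proved the corresponding asymptotics for Lipschitz disorder densities [8].

To measure the size of the eigenstates, choose a normalized eigenvector $\psi_n$ uniformly, then a site $i$ with probability $|\psi_n(i)|^2$, and set
$$Z=|\psi_n(i)|^{-2}.$$
The mean of $1/Z$ is the average inverse participation ratio (IPR). If $\ln Z/\ln N\to D$ in probability, then almost every eigenvector has almost all its weight on $N^{D+o(1)}$ sites, and vanishing weight on any set of $N^{D-\varepsilon}$ sites. Define
$$D(w)=\max\Big\{0,\ 1-\alpha-\frac{\pi\alpha w}{4}\Big\},$$
$$w_*=\min\Big\{\frac4\pi\Big(\frac1\alpha-1\Big),\ \frac{4\sin k_\alpha}{k_\alpha}\Big\},\qquad k_\alpha=\frac{\pi\alpha}{1+2\alpha}.$$
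Note that $w_*<4$ for every $\alpha$. Our first two results hold for an arbitrary sequence of graphs.

**Result I.** *If $w>w_*$, then $Z\to1$ in probability, so the average IPR tends to one. For each $E\in(-\frac12,\frac12)$, the rescaled eigenvalues $N(\lambda_n-E)$ converge to a Poisson process of unit intensity.*

**Result II.** *For all $w,\varepsilon>0$, one has $Z\le N^{D(w)+\varepsilon}$ with probability tending to one.*

Call a $d$-regular graph *pseudo-random* if any two distinct sites have at most $(1+N^{-c})d^2/N$ common neighbors, for some fixed $c>0$. For $\alpha>1/2$, a random regular graph has this property with probability tending to one, since its numbers of common neighbors are $d^2/N+O(d^3/N^2+d\sqrt{\ln N/N})$ [9]. For an explicit example, take the points of the projective space over $\mathbb F_q^{2r}$, with $r\ge2$ fixed and $q\to\infty$, and join distinct points that are orthogonal for a symplectic form.

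**Result III.** *If $\alpha>1/2$ and the graphs are pseudo-random, then $\ln Z/\ln N\to D(w)$ in probability for every $w>0$.*

For $\alpha>1/2$ the first term in $w_*$ is the smaller one. On these graphs the localization transition is therefore at
$$W_c=\Big(\frac4\pi+o(1)\Big)K\ln\frac NK. \tag{1}$$
The fractal dimension decreases linearly in $w$ from $1-\alpha$ and vanishes at $W_c$.

The closest earlier work is that of Herre, Karcher, Tikhonov and Mirlin [10]. They identified $K\ll W\ll K\ln K$ as a separate regime, estimated its correlation volume from the linearized cavity equation, and argued that smaller graphs look localized. This non-rigorous picture anticipates a shift of the transition, but their estimate does not give (1).

The origin of (1) can be seen heuristically. On a tree, the level broadening obeys $\Gamma_i=\eta+t^2\sum_j|G_{jj}|^2\Gamma_j$. Write $\Gamma=t^{2y}$. Passing through a site with detuning $t^b$ changes $y$ into $y'=y+1-b$. Only detunings between $\max(\Gamma,t^2)$ and $1$ are effective, and after summing over neighbors each interval $dy'$ has weight $2\,dy'/w$. If widths below $t^{2Y}$ are not resolved, the growth of the broadening is governed by $2\mathcal T/w$, where
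$$(\mathcal Th)(y)=\int_0^Y \mathbf 1\big(|y-1|\le y'\le y+1\big)\,h(y')\,dy'. \tag{2}$$
On the Bethe lattice $Y=\infty$ and $\|\mathcal T\|=2$, which gives $w=4$. On a finite graph the level spacing imposes $Y=1/2\alpha$. For $\alpha\ge1/2$ the top eigenvalue is then $(2/\pi)(1/\alpha-1)$, which gives (1).

The graphs we consider can have many short loops, so the tree recursion is not available for a proof. For the upper bound, we show that the small terms in the exact cavity formula cancel through the randomness of the potential alone. For the lower bound, we use the fact that at most one path between two given sites can be dominant at every step. If the broadening were too small, the expected number of such paths would be exponentially large in their length.

In conclusion, at polynomial connectivity there is a window below $W_L$ with Poisson statistics, and on pseudo-random graphs there is a non-ergodic delocalized phase. Unlike in the scenario of [1], the states in the Poisson window are localized. We do not determine the level statistics below $W_c$, nor the exact threshold for $\alpha\le1/2$, and we make no claim at fixed $K$.

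## Supplementary material

This supplement proves Results I–III. We write $L=\ln W$, so that $tKL\to1/w$, and $I_\kappa=[-\frac12+\kappa,\frac12-\kappa]$ for small fixed $\kappa>0$. Constants $C,c>0$ depend only on fixed parameters. The symbol $\mathbb E_j$ denotes the average over $V_j$.

### A. Cavity identities

Let $z=E+i\eta$, and let $G^{(S)}$ be the resolvent of $H$ with the sites of $S$ removed, extended by zero. Put $\tau_l=Te_l$. For $l\in S$ define
$$u_l^S=e_l-G^{(S)}\tau_l .$$
This is the unique vector that equals $e_l$ on $S$ and solves $(H-z)u=0$ outside $S$. Write $u_l=u_l^{\{l\}}$ and $n_l=\|u_l\|$. The Schur complement formula gives
$$G_{ll}=\frac1{V_l-\zeta_l},\qquad \zeta_l=z+\tau_l^TG^{(l)}\tau_l,\qquad G=G^{(l)}+G_{ll}\,u_lu_l^T. \tag{3}$$
The level broadening is $\Gamma_l=\operatorname{Im}\zeta_l=\eta n_l^2$. It does not depend on $V_l$. For $\eta\ge N^{-C}$,
$$\mathbb E_l\mathbf 1(|G_{ll}|>r)\le 2/r,\qquad \mathbb E_l|G_{ll}|\le CL. \tag{4}$$

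Wegner's bound [11] states that an interval $J$ contains on average at most $N|J|$ eigenvalues. Let $Z_i(E)=\zeta_i'(E)=1+\|G^{(i)}(E)\tau_i\|^2$. By the spectral theorem,
$$\|G^{(i)}(z)\tau_i\|^2\le Z_i(E)-1\le2\|G^{(i)}(z)\tau_i\|^2 . \tag{5}$$
The second inequality holds when $H^{(i)}$ has no eigenvalue within $\eta$ of $E$, hence with probability at least $1-2N\eta$.

The spectrum is almost surely simple. The eigenvalues with $\psi_n(i)\neq0$ solve $\zeta_i(\lambda)=V_i$, and $|\psi_n(i)|^{-2}=Z_i(\lambda_n)$. Changing variables from $V_i$ to $\lambda$ gives the spectral averaging formula
$$\mathbb E_i\sum_n|\psi_n(i)|^2f(\lambda_n,V_i)=\int d\lambda\,\mathbf 1\big(|\zeta_i(\lambda)|\le\tfrac12\big)\,f(\lambda,\zeta_i(\lambda)). \tag{6}$$
Since $\|T\|\le td\to0$, Wegner's bound and (6) imply, for any set $\mathcal B$,
$$\mathbb P(Z\in\mathcal B)\le2\kappa+o(1)+\frac1N\sum_i\int_{I_\kappa}\mathbb P(Z_i(E)\in\mathcal B)\,dE. \tag{7}$$
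It therefore suffices to study $Z_i(E)$ for $E\in I_\kappa$.

By a *system* we mean the model on an induced subgraph, with some potentials possibly frozen at $\pm\frac12$. The other sites are called random.

### B. The resolvent at the scale of the hopping

Let $s=tL^6$, $z_0=E+is$, $E\in I_\kappa$ and $0<\eta\le s$.

**Lemma 1.** *In any system, outside an event of probability $e^{-L^2}$, the following hold for all sites $i,j$ of the original graph and all vectors $v$:*
$$|\tau_i^TG(z_0)\tau_j|\le Ct,\qquad \|G(z_0)\tau_j\|\le CL^{-3},$$
$$|\tau_j^T(G(z)-G(z_0))v|\le CtL^3\|G(z)v\|.$$

*Proof.* Put $D_k=V_k-z_0$ and $q_k=s/|D_k|+\mathbf 1(|V_k-E|\ge\kappa)$. The variables $1/|D_k|$ and $q_k/|D_k|$ are at most $2/s\le CKL^{-5}$. Their means are at most $CL$ and $C$. By Chernoff's inequality, except with probability $CNe^{-cL^5}$,
$$t\sum_{k\sim j}\frac1{|D_k|}\le C,\qquad t\sum_{k\sim j}\frac{q_k}{|D_k|}\le\frac CL\qquad\text{for all } j. \tag{8}$$

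For nonnegative diagonal matrices $f,g$, Cauchy–Schwarz gives
$$\|f^{1/2}Tg^{1/2}\|^2\le\Big(t\max_j\sum_{k\sim j}f_k\Big)\Big(t\max_j\sum_{k\sim j}g_k\Big).$$
Hence $B=|D|^{-1/2}T|D|^{-1/2}$ satisfies $\|B\|\le C$ and $\|q^{1/2}B\|^2\le C/L$. Also $\|Be_k\|^2\le Ct/s=CL^{-6}$.

Let $\Theta=\bar D/|D|$ and $\theta_k=\mathbf 1(|V_k-E|<\kappa)(V_k-E)/|D_k|$. Since $|\Theta_k-\theta_k|\le q_k$, we have $\|B(\Theta-\theta)B\|\le C/L$.

Now condition on all $|V_k-E|$. This fixes $B$, and the $\theta_k$ have independent symmetric signs. For symmetric $N\times N$ matrices $A_k$ and such signs, Tropp's inequality [12] reads
$$\mathbb P\Big(\Big\|\sum_k\pm A_k\Big\|>r\Big)\le2N\exp\Big(-\frac{r^2}{2\|\sum_kA_k^2\|}\Big).$$
Apply it to $B\theta B=\sum_k\theta_k(Be_k)(Be_k)^T$, for which $\|\sum_kA_k^2\|\le CL^{-6}$. We obtain $\|(\Theta B)^2\|\le\frac12$, except with probability $2Ne^{-cL^6}$.

It follows that
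$$|D|^{1/2}G(z_0)|D|^{1/2}=\big(1-(\Theta B)^2\big)^{-1}(1-\Theta B)\Theta$$
has norm at most $C$. By (8), $\||D|^{-1/2}\tau_j\|^2\le Ct$, which gives the first two bounds. The third follows from $G(z)-G(z_0)=(z-z_0)G(z_0)G(z)$. ∎

### C. Cancellation of the small terms

In Sections C and D we fix $E\in I_\kappa$ and $\eta=t^a$, with $a>1$. Let $M\ge1$ be the maximum of $\mathbb E\,n_i$ over all systems and sites. It is finite because $\eta>0$.

By (3) and (4), $\mathbb E\|Ge_j\|\le CLM$ at a random site. Let $M'$ be the maximum of $\mathbb E\|Ge_j\|$ over frozen sites. At such a site $|V_j-z|\ge\kappa$, and $(V_j-z)Ge_j=e_j-G\tau_j$. Thus $\kappa M'\le1+td\max(CLM,M')$, and so
$$M'\le CM. \tag{9}$$

Fix a site $i$ of a system, and let $\chi(r)=\min(r,r^2)$. For $j\sim i$ put
$$v_j=T_{ij}G^{(i)}e_j,\qquad r_j=\|v_j\|,\qquad U=\sum_jv_j=G^{(i)}\tau_i,\qquad\beta=\sum_j\chi(r_j).$$
The next lemma says that terms smaller than one effectively add in squares.

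**Lemma 2.** *There is a random variable $X\ge0$ such that*
$$\|U\|\le(1+L^{-1})(\beta+L^{-1})+X,\qquad \mathbb EX\le CM\frac{\ln L}{L}.$$

*Proof.* Let $\vartheta$ vanish on $[0,1]$, equal one on $[1+L^{-1},\infty)$, and be linear in between. The map $\Psi(p)=\vartheta(\|p\|)\,p/\|p\|$ satisfies
$$\|\Psi(p)-\Psi(p')\|\le CL\,\frac{\|p-p'\|}{1+\|p'\|}. \tag{10}$$
Set $\Phi=\Psi\big(U/(\beta+L^{-1})\big)$ and $X=\|\Phi\|(\|U\|-\beta)$. Then $X\ge0$, and the first inequality of the lemma holds. Since $\|\Phi\|\|U\|=\sum_j\operatorname{Re}\langle\Phi,v_j\rangle$,
$$X\le\sum_j\operatorname{Re}\langle\Phi,v_j\rangle\,\mathbf 1(r_j\le1). \tag{11}$$
By (9), the frozen neighbors contribute at most $CM/L$ to the mean.

Fix a random neighbor $j$. Write $u=u_j^{\{i,j\}}$, $g=G^{(i)}_{jj}$ and $r=r_j=t|g|\|u\|$. A superscript $0$ marks quantities computed with $G^{(ij)}$ in place of $G^{(i)}$. They do not depend on $V_j$. By (3),
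$$v_k=v_k^0+u(k)\,v_j,\qquad U=U^0+g\,(\tau_i^Tu)\,u. \tag{12}$$
Lemma 1, applied to $G^{(ij)}$, gives
$$|\tau_i^Tu|\le CtL^3(1+\|U^0\|),\qquad |u(k)|\le c_k+CL^3r_k^0,\qquad\sum_kc_k^2\le C.$$
The exceptional events contribute at most $de^{-L^2}$ to the mean of (11).

Suppose $r\le L^{-5}$. We use $|\chi(x+e)-\chi(x)|\le2\min(x,1)|e|+2\chi(|e|)$, Cauchy–Schwarz, and $\chi(\theta x)\le\theta\chi(x)$ for $\theta\le1$. Together with (12), they give
$$|\beta-\beta^0|\le CL^3r(1+\beta^0),\qquad\|U-U^0\|\le CL^3r(1+\|U^0\|).$$
By (10), $\|\Phi-\Phi^0\|\le C\min(1,L^5r)$. This bound is trivial for larger $r$. By the tail bound in (4),
$$\mathbb E_j\big[\|\Phi-\Phi^0\|\,r\,\mathbf 1(r\le1)\big]\le Ct\|u\|\ln L. \tag{13}$$

It remains to bound the term with $\Phi^0$. Its average is at most $t\|u\|\,|\mathbb E_j[g\mathbf 1(r\le1)]|$. The imaginary part of $g$ integrates to at most $\pi$. The real part is odd in $V_j-\operatorname{Re}\zeta_j$, while the cutoff is even. On the part of $[-\frac12,\frac12]$ that has no mirror image in this interval, $|g|\le\max_\pm|g^\pm|$, where $g^\pm$ is the value at $V_j=\pm\frac12$. So the term is at most
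$$t\|u\|(\pi+|g^+|+|g^-|).$$
Here $\|u\||g^\pm|$ equals $\|G^{(i)}e_j\|$ with $j$ frozen. By (9), the mean is at most $CtM$. Adding (13) and summing over $j$ proves the lemma. ∎

### D. Upper bound on the level broadening

Put $a_*=1+\pi w/4$. The following argument is a fractional moment estimate in the spirit of [13], with a scale-dependent weight.

**Lemma 3.** *Suppose that $1<a<a_*$, or that $a>1$ and $4\sin k/k<w$ with $k=\pi/(a+2)$. Then $M\le C$, uniformly in $E\in I_\kappa$.*

*Proof.* Let $Y=a/2$. We first find a positive, nondecreasing Lipschitz function $h$ on $[0,Y]$ with $\mathcal Th\le\lambda h$ and $2\lambda<w$.

In the first case put $\ell=a-1$ and $h_0(y)=\sin\big(\pi(y+Y-1)_+/2\ell\big)$. For $1-Y\le y\le Y$,
$$\int_{1-y}^Yh_0=\frac{2\ell}\pi h_0(y),\qquad\int_{1-y}^Y1\le\ell\,h_0(y).$$
So $h=h_0+\iota$ works for small $\iota>0$, with $\lambda=2\ell/\pi+\iota\ell$. In the second case take $h(y)=\sin k(y+1)$. It is nonnegative on $[-1,Y+1]$, and $\int_{y-1}^{y+1}h=(2\sin k/k)\,h(y)$.

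Restrict $h$ to $[0,Y]$ and extend it by constants on both sides. Define
$$\varphi(r)=r\,h\big(Y-\ln r/L\big).$$
For large $N$ this function is increasing and comparable to $r$. Since $\varphi(r)/r$ is nonincreasing, $\varphi$ is subadditive and $\varphi(\theta r)\le\theta\varphi(r)$ for $\theta\ge1$.

Let $B_j$ be the event that $|G^{(j)}_{kk}|>t^{-2}$ for some random neighbor $k$ of $j$. It does not depend on $V_j$. Let $F$ be the maximum of $\mathbb E[\varphi(n_j)\mathbf 1(B_j^c)]$ over all systems and sites.

*Very strong resonances.* Let $j\sim k$ be random sites and $S=\{j,k\}$. Then
$$Ge_j=G_{jj}u_j^S+G_{jk}u_k^S,\qquad G_{jk}^2=G_{jj}\big(G_{kk}-G^{(j)}_{kk}\big).$$
By (4), the average of $|G_{jj}|\mathbf 1(|G^{(j)}_{kk}|>t^{-2})$ over $V_j,V_k$ is at most $CLt^2$. By Cauchy–Schwarz, the same average with $|G_{jk}|$ in place of $|G_{jj}|$ is at most $CLt$. The vectors $u_j^S,u_k^S$ do not depend on $V_j,V_k$. Summing over $k$,
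$$\mathbb E\big[t\|Ge_j\|\mathbf 1(B_j)\big]\le Cdt^2LM\le \frac{CM}{dL}. \tag{14}$$

*One step.* At a random site $j$ write $\Gamma_j=t^{2y}$, so that $y=Y-\ln n_j/L\le Y$. We claim that
$$\mathbb E_j\big[\varphi\big(\chi(tn_j|G_{jj}|)\big)\mathbf 1(|G_{jj}|\le t^{-2})\big]\le t(2\lambda L+C)\,\varphi(n_j). \tag{15}$$
Let $\delta=|V_j-\operatorname{Re}\zeta_j|$. Each of the regions $\delta\le\max(\Gamma_j,t^2)$ and $\delta\ge1$ contributes at most $Ctn_j$. So does the region $\delta\ge tn_j$, where $\chi$ is quadratic.

The remaining region is empty if $y<0$. Otherwise bound $|G_{jj}|$ by $1/\delta$ and put $\delta=t^{y+1-y'}$. Then $|y-1|\le y'\le\min(y+1,Y)$, and the contribution is at most $2tLn_j(\mathcal Th)(y)$. This proves (15).

*Closing the estimate.* Start from $n_i\le1+\sum_jr_j$. Apply (4), (9) and (14) in the system without $i$. This gives $M\le1+CF+CM/L$, so $M\le C(1+F)$.

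Next, Lemma 2 and subadditivity give
$$\varphi(n_i)\le C+CX+(1+L^{-1})\sum_j\varphi(\chi(r_j)).$$
On $B_i^c$ we may insert the cutoff of (15) for every random neighbor. Using (9), (14) and (15),
$$F\le\Big(\frac{2\lambda}w+o(1)\Big)F+C+CM\frac{\ln L}L .$$
Since $2\lambda<w$, both $F$ and $M$ are bounded. ∎

### E. Level statistics and inverse participation ratio

*Proof of Result I.* For $w>w_*$, Lemma 3 applies with some $a>1/\alpha$, so that $N\eta\to0$. By (4),
$$\mathbb E\min(1,\beta)\le\sum_j\mathbb E\min(1,r_j^2)\le4tdM\to0 .$$
Lemma 2 and (5) then give $Z_i(E)\to1$ in probability, uniformly in $i$ and $E\in I_\kappa$. By (7), $Z\to1$.

For real $\lambda,\mu$, Cauchy–Schwarz and the resolvent identity give
$$|\zeta_i(\lambda)-\lambda|^2\le t^2d\,(Z_i(\lambda)-1),$$
$$\Big|\frac{\zeta_i(\mu)-\zeta_i(\lambda)}{\mu-\lambda}-1\Big|^2\le(Z_i(\lambda)-1)(Z_i(\mu)-1). \tag{16}$$
Both right-hand sides tend to zero in probability.

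Let $J_0$ be a finite union of bounded intervals and $J=E+J_0/N$. Let $\nu$ and $\nu_i$ count the eigenvalues of $H$ and $H^{(i)}$ in $J$. By the inertia formula for Schur complements, the numbers of eigenvalues of $H$ and $H^{(i)}$ below $\mu$ differ by $\mathbf 1(V_i<\zeta_i(\mu))$. Apply (16) at the endpoints of $J$. Each of the following holds with probability $1-o(1)$, uniformly in $i$ and $\lambda\in J$:

- If $V_i$ is set to $\zeta_i(\lambda)$, then $|V_i|\le\frac12$ and $\nu=\nu_i+1$.
- If $V_i$ is random, then $\nu=\nu_i$, because the values of $\zeta_i$ at the endpoints are $O(1/N)$ apart.

Summing (6) over $i$ gives, for bounded $f$,
$$\mathbb E[\nu f(\nu)]=|J_0|\,\mathbb Ef(\nu+1)+o(1).$$
This is the Chen–Stein identity. It yields $k\,\mathbb P(\nu=k)=|J_0|\,\mathbb P(\nu=k-1)+o(1)$. Since $\mathbb E\nu\le|J_0|$, the law of $\nu$ converges to the Poisson law with mean $|J_0|$. By Kallenberg's criterion [14], convergence of means and void probabilities on all such $J_0$ implies convergence of the point process. ∎

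*Proof of Result II.* Let $1<a<a_*$ and $0<\eta<t^a$. The function $\Gamma_i$ is positive and harmonic in the upper half-plane. By Jensen's inequality, $\sqrt{\Gamma_i(E+it^a)}$ dominates the Poisson integral of $\sqrt{\Gamma_i(\cdot+i\eta)}$. Integrate over $E\in I_{\kappa/2}$ and use Lemma 3:
$$\int_{I_\kappa}\mathbb E\sqrt{\Gamma_i(E+i\eta)}\,dE\le Ct^{a/2}. \tag{17}$$
Take $a$ just below $\min(a_*,1/\alpha)$ and $\eta=N^{-1-\varepsilon}$. Markov's inequality, (5) and (7) give $Z\le N^{1+2\varepsilon}t^a$ with probability tending to one. Finally, $1-\alpha\min(a_*,1/\alpha)=D(w)$. ∎

### F. Loops on pseudo-random graphs

We now prove the lower bound in Result III. We may assume $D(w)>0$, that is, $a_*<1/\alpha<2$. From here on $E$ is an additional random variable, uniform in $I_\kappa$. Fix $0<\varepsilon_0<D(w)$ and set
$$\eta=N^{-1+\varepsilon_0},\qquad x_*=t^{a_*},\qquad\xi=\frac{x_*}{\sqrt{N\eta}}+t^2\sqrt{\frac{x_*}\eta}.$$
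Then $t^2\ll1/N\ll\eta\ll x_*\ll t$, each ratio being at least a power of $K$. So we can fix an arbitrarily small $\sigma>0$ with
$$\xi\le x_*K^{-10\sigma},\qquad a_*+\sigma<2 .$$

"With high probability" means with probability at least $1-K^{-c}$. We write $A\prec B$ if, for every $\varepsilon>0$, $|A|\le K^\varepsilon B$ with high probability. Union bounds over $L^{C}$ events are harmless.

By (17), on every induced subgraph,
$$\mathbb E\sqrt{\Gamma_i}\le K^{o(1)}\sqrt{x_*},\qquad\text{hence}\qquad\Gamma_i\prec x_*. \tag{18}$$
For $k,l\in S$ put $\gamma_l=\eta\|u_l^S\|^2$ and $\Sigma_{kl}=\tau_k^TG^{(S)}\tau_l$. Lemma 1 and $\|G(z)\tau_l\|\le(1+s/\eta)\|G(z_0)\tau_l\|$ give
$$|\Sigma_{ll}|\le Ct^2L^6/\eta\le K^{-c}, \tag{19}$$
except with probability $e^{-L^2}$.

**Lemma 4.** *For fixed $\varepsilon>0$, $\hat x=K^\varepsilon x_*$ and large $N$,*
$$\frac1{N^2}\sum_{j\ne l}\mathbb E\big[|u_l(j)|\,\mathbf 1(\Gamma_l\le\hat x)\big]\le K^\varepsilon\xi .$$

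*Proof.* Take $S=\{j,l\}$, $b=\Sigma_{jl}-T_{jl}$ and $\rho=|b|/\sqrt{\gamma_l}$. All quantities below are bounded by powers of $N$, so the exception in (19) is negligible. We have
$$u_j=u_j^S+b\,G^{(j)}_{ll}u_l^S,\qquad u_l=u_l^S+b\,G^{(l)}_{jj}u_j^S .$$

Since $|G^{(j)}_{ll}|\le1/\gamma_l$, the first identity gives $\sqrt{\Gamma_j}\le\sqrt{\gamma_j}+\rho$. By (19), $\mathbb E_l|G_{ll}^{(j)}|^2\ge1/\gamma_l$. Hence
$$\mathbb E_l\frac{|u_j(l)|^2}{\sqrt{\Gamma_j}}\ge A,\qquad A=\frac{\rho^2}{\sqrt{\gamma_j}+\rho}.$$
Because $\sum_l|u_j(l)|^2=\Gamma_j/\eta$, we get $\sum_{l\ne j}\mathbb EA\le\mathbb E\sqrt{\Gamma_j}/\eta$. Moreover $\rho\le A+(A\sqrt{\gamma_j})^{1/2}$. By Cauchy–Schwarz and (18),
$$\frac1N\sum_{l\neq j}\mathbb E\rho\le K^{o(1)}\sqrt{\frac{x_*}{N\eta}}.$$

It remains to show that $\mathbb E_j[|bg|\mathbf 1(\Gamma_l\le\hat x)]\le CL\rho\sqrt{\hat x}$, where $g=G_{jj}^{(l)}$. If $\gamma_l\le16\hat x$, this follows from (4).

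Otherwise use the second identity. Every $g$ compatible with $\Gamma_l\le\hat x$ has $|bg|\sqrt{\gamma_j/\gamma_l}\in[\frac34,\frac54]$, and two such values differ by at most $C|g|\sqrt{\hat x/\gamma_l}$. Since $1/g$ is a translate of $V_j$, the corresponding $V_j$ have measure at most $C|g|^{-1}\sqrt{\hat x/\gamma_l}$. The average is thus at most $C\rho\sqrt{\hat x}$. ∎

Now choose a uniform non-backtracking path with $m$ sites, $2\le m\le\lceil L^2\rceil$, independently of $E$ and $V$. Label its sites $1,\dots,m$, call their set $S$, and let $\partial k$ be the set of neighbors of $k$ outside $S$.

**Lemma 5.** *With high probability the path has no repeated sites and no chords, and $|\Sigma_{k,k+1}|\le tK^{-c}$ for all $k$. Moreover,*
$$\sqrt{\gamma_k}-\sqrt{\Gamma_k}\prec t\sqrt{x_*},$$
$$t\max_{j\in\partial k}|u_l^S(j)|\prec\xi\quad(k\ne l),\qquad\Sigma_{kl}\prec\xi\quad(|k-l|\ge2).$$

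*Proof.* By pseudo-randomness, a non-backtracking walk of two or more steps ends at any given site with probability at most $C/N$. This excludes repetitions and chords with high probability. Together with Lemma 4, (18) and Markov's inequality, it also gives
$$u_l(k)\prec\xi\quad(|k-l|\ge2),\qquad t\sum_{j\in\partial k}|u_l(j)|\prec\xi\quad(k\ne l). \tag{20}$$
For $|k-l|=1$, use the equation $(V_k-z)u_l(k)=t\sum_{j\sim k}u_l(j)$. Since $1/|V_k-z|\prec1$, it gives $u_l(k)\prec t$.

Let $(c_{kl})$ be the inverse of the matrix $(u_l(k))_{k,l\in S}$. Its Neumann series shows that $c_{kl}-\delta_{kl}\prec t$, and that $c_{kl}\prec\xi$ for $|k-l|\ge2$. By the uniqueness property of $u_l^S$,
$$u_l^S=\sum_{l'}c_{l'l}\,u_{l'} .$$
With (18), this gives the estimate on $\gamma_k$.

Evaluate the same sum on $\partial k$, for $k\neq l$. The terms $l'\ne k$ are controlled by (20). For the term $l'=k$ use
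$$t\max_j|u_k(j)|\le tn_k\prec t\sqrt{x_*/\eta},\qquad t\sum_{j\in\partial k}|u_k(j)|\le t\sqrt d\,n_k\prec K^{-c}.$$
Multiplied by $c_{kl}\prec t$, the first bound gives the estimate on the maximum. Since $|\Sigma_{kl}|\le t\sum_{j\in\partial k}|u_l^S(j)|$, the second gives $\Sigma_{kl}\prec\xi+K^{-c}|c_{kl}|$. This proves both estimates on $\Sigma$. ∎

### G. Counting dominant paths

The idea that a large expected number of resonant paths forces delocalization goes back to Aizenman and Warzel [15], who developed it on trees. Here we compare that number with a deterministic upper bound.

**Lemma 6.** *Let $m=\lceil L^2\rceil$. With high probability, some site of the path has $\Gamma_k\ge x_*K^{-2\sigma}$.*

*Proof.* Call a self-avoiding path *dominant* if, for every $k<m$, the site $k+1$ is the unique maximizer of $|G^{(1,\dots,k)}_{jm}|$ among the neighbors $j$ of $k$. Given $E$ and $V$, a dominant path is determined by its endpoints. There are at least $NK^{m-1}$ non-backtracking paths, so
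$$\mathbb P(\text{dominant})\le NK^{-(m-1)}. \tag{21}$$

Put $Y=(a_*+\sigma)/2$ and $x=t^{2Y}$. Let $\mathcal A$ be the event that:

- the path has no repetitions or chords;
- $|\Sigma_{kk}|\le\kappa/2$ and $|\Sigma_{k,k+1}|\le tK^{-c}$ for all $k$;
- the quantities bounded by $\xi$ in Lemma 5 are at most $x$;
- $\gamma_k\le x$ for all $k$.

This event does not depend on the potentials on $S$. By Lemma 5 and (19), it suffices to show that $\mathbb P(\mathcal A)\le K^{-c}$. We condition on everything except those potentials and assume $\mathcal A$.

The Schur complement of $H-z$ on $S$ is $V-z+T-\Sigma$. Write it as $J+\Delta$, where $J$ is the real part of its tridiagonal part. Since $|\operatorname{Im}\Sigma_{kl}|\le\sqrt{\gamma_k\gamma_l}$, all entries of $\Delta$ are at most $x$ in modulus. The off-diagonal entries of $J$ have modulus $t_k=t(1+O(K^{-c}))$.

Introduce the pivots
$$\delta_m=J_{mm},\qquad\delta_k=J_{kk}-t_k^2/\delta_{k+1}.$$
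The map $(V_2,\dots,V_m)\mapsto(\delta_2,\dots,\delta_m)$ preserves volume. Write $|\delta_k|=t^{1+y_k-y_{k-1}}$ with $y_m=Y$, and consider the region
$$y_{k-1}\le Y,\qquad y_k+y_{k-1}\ge1+\sigma/2\qquad(2\le k\le m). \tag{22}$$

*Probability of the region.* All $y_k$ lie in $[Y-\ell,Y]$, where $\ell=a_*-1+\sigma/2<1$. So $t^{1+\ell}\le|\delta_k|\le t^{1-\ell}$ and $J_{kk}=o(1)$ for $k\geq2$. The whole region therefore lies in the support of the potentials.

The operator $f\mapsto\int_{1+\sigma/2-y}^Yf$ has the eigenfunction $\sin(\pi(y-Y+\ell)/2\ell)$, with eigenvalue $2\ell/\pi$. This function is at most one, and equals one at $Y$. So the $y$-volume of (22) is at least $(2\ell/\pi)^{m-1}$.

Each pivot has two signs. The Jacobian is $L^{m-1}\prod_k|\delta_k|=(tL)^{m-1}t^{Y-y_1}$, and $t^{Y-y_1}\ge t$. The probability of (22) is therefore at least
$$t\,(4tL\ell/\pi)^{m-1}. \tag{23}$$

*The path is dominant in this region.* Put $p_k=t^{y_k-Y}\ge1$, so that $|\delta_k|=tp_k/p_{k-1}$. Fix $k<m$. Let $R$ and $\tilde R$ be the inverses of the restrictions of $J$ and $J+\Delta$ to $\{k+1,\dots,m\}$. Iterating (3),
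$$R=\sum_{n>k}\frac{\omega_n\omega_n^T}{\delta_n},\qquad|\omega_n(l)|=(1+o(1))\frac{p_n}{p_l}\,\mathbf 1(l\ge n).$$
By (22), $p_np_{n-1}\le t^{1+\sigma/2}/x$. Consequently
$$\|R\|\le\frac{2m^2t^{\sigma/2}}x,\qquad t\|Re_{k+1}\|\le2\sqrt m\,p_k,\qquad t|R_{k+1,m}|=(1+o(1))p_k .$$
Since $\|\Delta\|\le mx$, we have $\|\tilde R\|\le2\|R\|$. The identity $\tilde R=R-R\Delta\tilde R$ then gives
$$t\,|G^{(1,\dots,k)}_{k+1,m}|=t|\tilde R_{k+1,m}|=(1+o(1))p_k\ge\tfrac12 .$$
On the other hand, for $j\in\partial k$,
$$t\,|G^{(1,\dots,k)}_{jm}|=t\Big|\sum_{l>k}u_l^S(j)\tilde R_{lm}\Big|\le mx\|\tilde R\|=o(1).$$
So the path is dominant.

Comparing (21) and (23),
$$\mathbb P(\mathcal A)\le\frac Nt\Big(\frac{4tKL\ell}{\pi}\Big)^{-(m-1)}.$$
The expression in parentheses tends to $\ell/(a_*-1)>1$. As $m\ge L^2$, the right side is smaller than any power of $1/K$. ∎

### H. Fractal dimension of the wave-functions

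It remains to pass from some sites to almost all sites. Call a site *broad* if $\Gamma\ge x_*K^{-2\sigma}$, and *narrow* if $\Gamma\le x_*K^{-6\sigma}$.

**Lemma 7.** *For a uniform directed edge $(i,j)$, the probability that $i$ is narrow and $j$ is broad is at most $K^{-c}$.*

*Proof.* Take $S=\{i,j\}$ and use the notation of (12). Suppose that $i$ is narrow and $j$ is broad. By (18), (19) and Lemma 5, up to an event of probability $K^{-c}$,
$$\gamma_i\le4x_*K^{-6\sigma},\qquad\tfrac14x_*K^{-2\sigma}\le\gamma_j\le tK^\sigma,$$
$$t\max_{k\in\partial i}|u(k)|\le x_*K^{-9\sigma},\qquad|\Sigma_{ij}|\le tK^{-c},\qquad|\Sigma_{jj}|\le\kappa/2 .$$
These inequalities define an event $\mathcal A'$ that does not depend on $V_j$. Given $\mathcal A'$, the resonance $|V_j-E-\operatorname{Re}\Sigma_{jj}|\le tK^\sigma$ has probability $2tK^\sigma$.

At resonance $\|v_j\|\ge\frac12K^{-\sigma}\|u\|$, while $\|U^0\|\le4K^{-2\sigma}\|u\|$. Since $\tau_i^Tu=T_{ij}-\Sigma_{ij}$, equation (12) gives $\|U-v_j\|=o(\|v_j\|)$.

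For $k\in\partial i$, the identity $\eta G^*G=\operatorname{Im}G$ gives
$$\frac{|\langle u,v_k^0\rangle|}{\|u\|}=\frac{t\,|\operatorname{Im}u(k)|}{\gamma_j}\,\|u\|=o(\|v_j\|).$$
Also $u(k)=o(1)$. Projecting on $u$, we find $\|U-v_k\|\ge(1-o(1))\|v_j\|$.

Thus $j$ is the unique minimizer of $\|U-v_k\|$ among the neighbors of $i$. At most one of the $d$ neighbors has this property. Hence $2tK^\sigma\,\mathbb P(\mathcal A')\le1/d$, that is, $\mathbb P(\mathcal A')\le CLK^{-\sigma}$. ∎

*Proof of Result III.* Given $E$ and $V$, let $f$ and $f'$ be the fractions of broad and narrow sites. The path meets a broad site with conditional probability at most $mf$. By Lemma 6, $f\ge1/(2\lceil L^2\rceil)$ with high probability.

Pseudo-randomness gives $\operatorname{Tr}A^4\le Nd^2+(1+N^{-c})d^4$ for the adjacency matrix $A$. So all its eigenvalues except the top one are at most $dK^{-c'}$ in modulus, for some $c'>0$. The fraction of directed edges from a narrow to a broad site is then at least $ff'-K^{-c'}$.

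By Lemma 7, $\mathbb E[ff']$ is at most a negative power of $K$. Hence $f'\to0$ in probability. By (5), for a uniform site $i$, with probability tending to one,
$$Z_i(E)\ge\frac{\Gamma_i}\eta\ge N^{1-\varepsilon_0}\,t^{a_*}K^{-6\sigma}=N^{D(w)-\varepsilon_0-6\alpha\sigma+o(1)}.$$
The numbers $\varepsilon_0$, $\sigma$ and $\kappa$ are arbitrarily small. Equation (7) and Result II complete the proof. ∎
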